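\documentclass[onecolumn,11pt]{IEEEtran}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{cite,amsmath,amssymb,amsthm,algorithm,algorithmic,enumerate}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\def\R{\mathbb{R}}
\def\Exp{\mathbb{E}}
\def\Ecal{\mathcal{E}}
\def\Fcal{\mathcal{F}}
\def\Ical{\mathcal{I}}
\def\Rcal{\mathcal{R}}
\DeclareMathOperator{\Tr}{tr}
\newcommand{\tran}{^{\mathsf T}}
\newcommand{\bkt}[1]{\langle #1\rangle}
\newcommand{\lbkt}[1]{\langle\!\langle #1\rangle\!\rangle}
\newcommand{\Xhat}{\widehat X}
\newcommand{\Xtil}{\widetilde X}
\newcommand{\Pr}{}

\title{Minimax Optimal Completion of Arbitrarily Conditioned Matrices at the Degrees-of-Freedom Limit}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Completing a low-rank matrix from a random subset of its entries takes at least as many samples as the matrix has degrees of freedom. We show that a polynomial-time algorithm works down to this limit when the rank is proportional to the dimensions and the singular vectors are uniformly random. The singular values are unknown and may be arbitrarily ill conditioned. Let $p$ be the fraction of entries observed and $d$ the number of degrees of freedom per entry. For every $p>d$, the mean squared error (MSE) per entry of the algorithm comes arbitrarily close to, or below, $d(1-d)/(p-d)$ times the noise variance. Without noise, it can therefore be made arbitrarily small. A matching lower bound shows that this expression is the exact asymptotic minimax risk in Gaussian noise, and that the risk is unbounded for $p\le d$. The algorithm is an adaptive form of vector approximate message passing (VAMP) that refits its singular value denoiser in every iteration. Its analysis combines a state evolution (SE) theorem for entry sampling with an inequality for free Fisher information.
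\end{abstract}

\section{Introduction}

Suppose that an unknown matrix $X^0\in\R^{M\times N}$, with $M\le N$ and rank at most $r$, is observed through
\begin{equation}\label{eq:model}
Y=B\circ(X^0+W),\qquad B_{ij}\sim\mathrm{Bernoulli}(p)\ \text{i.i.d.},
\end{equation}
where $\circ$ is the entrywise product and $W$ is noise. Matrix completion is the task of estimating $X^0$ from $(Y,B)$. The matrices of rank $r$ form a manifold of dimension $r(M+N-r)$, so the number of degrees of freedom per entry is
\[
d_N:=\frac{r(M+N-r)}{MN}.
\]
With fewer than $d_NMN$ samples, a generic matrix of rank $r$ has infinitely many completions. Two basic questions follow. Can an efficient algorithm succeed at every sampling rate above this limit? If so, what is the smallest error attainable in noise?

Existing guarantees determine the order of the answers. Convex and spectral methods succeed when the sample size exceeds the degrees of freedom by a large constant or a logarithmic factor \cite{CR09,KMO10,Gross11,Yan26}. Minimax rates in noise are known up to similar factors \cite{CP10,KLT11,NW12}, and the sharp constant is known when $p$ is much larger than $d_N$ \cite{CFMY19}. Thresholds are usually compared in the regime where $r$ is proportional to $N$. There, nuclear norm minimization with Gaussian measurements needs a rate equal to the minimax risk of soft singular value thresholding \cite{DGM13,DG14}. For square matrices of small relative rank, this is about $3d_N$. Experiments and statistical physics calculations have long suggested that nonconvex methods can approach $d_N$ itself \cite{TW13,KKMSZ16,RG18}. To our knowledge, this has not been proved for entry sampling.

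Message passing is a natural candidate. With Gaussian measurements, SE holds for singular value denoisers \cite{BMN20}, and the Bayes limits for a given rotationally invariant prior have been computed \cite{Erba25,Xu25}. SE has also been extended to rank-one quadratic measurements \cite{NLS26}. These results do not cover entry sampling. Iterations of the VAMP type \cite{RSF19,MP17} that alternate between entries and singular values were proposed in \cite{TARM19} and, recently, in \cite{He26}, where the required Gaussian equivalence is stated as a conjecture.

Our starting point is the adaptive VAMP method of Fletcher, Sahraee-Ardakan, Schniter and Rangan \cite{FSSR17}. Their idea is to refit the denoiser in each iteration from finitely many empirical averages of its own input. These averages have deterministic limits, so SE survives the adaptation. SE in turn shows that the input behaves as signal plus white Gaussian noise, so the fit learns the right denoiser. We apply this idea to singular values. The theorems of \cite{FSSR17} cannot be invoked directly, since our denoiser is not separable and the sampling operator is not rotationally invariant.

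The paper establishes three results.
\begin{itemize}
\item \emph{State evolution for entry sampling:} For Haar-distributed singular vectors, the errors and the fitted parameters of adaptive VAMP converge to limits given by a scalar recursion (Theorem~\ref{thm:se}).
\item \emph{Completion at the degrees-of-freedom limit:} The fitted denoiser is asymptotically as accurate as an oracle that knows the tangent space at $X^0$, whatever the singular values are (Theorem~\ref{thm:tune}). Consequently, the algorithm succeeds for all $p>d:=\lim d_N$ (Theorem~\ref{thm:upper}).
\item \emph{Minimax optimality:} No estimator, efficient or not, has a smaller worst-case risk (Theorem~\ref{thm:lower}). The asymptotic minimax ratio of the MSE per entry to the noise variance is exactly
\[
\frac{d(1-d)}{p-d}\quad\text{for }p>d,\qquad \infty\quad\text{for }p\le d .
\]
\end{itemize}

\section{VAMP with Spectral Adaptation}

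For matrices of any size, put $\bkt{A,A'}:=\Tr(A\tran A')/M$ and $|A|^2:=\|A\|_F^2/M$. The operator norm is $\|A\|$. If $A\in\R^{M\times N}$ has singular value decomposition $\sum_is_iu_iv_i\tran$ and $\phi$ is an odd function, write
\[
\phi(A):=\sum_{i=1}^M\phi(s_i)u_iv_i\tran,\qquad
\nu_A:=\frac1{2M}\sum_{i=1}^M(\delta_{s_i}+\delta_{-s_i}).
\]

\begin{algorithm}[t]
\caption{Adaptive VAMP for matrix completion}\label{algo}
\begin{algorithmic}[1]
\REQUIRE Data $(Y,B)$, rate $p$, rank bound $r$, number of filters $K$, number of iterations $N_{\rm it}$.
\STATE $\Xtil_0=0$
\FOR{$k=0,\dots,N_{\rm it}-1$}
\STATE // Linear estimation
\STATE $R_k=\Xtil_k+p^{-1}(Y-B\circ\Xtil_k)$ \label{line:lin}
\STATE // Parameter update
\STATE $\Gamma_k=\Gamma(\nu_{R_k})$,\quad $\alpha_k=\alpha(\nu_{R_k})$,\quad $c_k=T(\Gamma_k,\alpha_k)$ \label{line:fit}
\STATE // Denoising
\STATE $\Delta_k=\sum_{a=0}^Kc_{ka}\psi_a(R_k)$,\quad $\Xtil_{k+1}=R_k-\Delta_k$ \label{line:den}
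\STATE $\Xhat_k=R_k-(1-d_N)\Delta_k$ \label{line:out}
\ENDFOR
\end{algorithmic}
\end{algorithm}

Algorithm~\ref{algo} lists the steps. Line~\ref{line:lin} is the linear stage of VAMP. Because the sampling operator is a projection, the precision parameters of that stage cancel. It remains to describe the denoiser and how it is fitted.

\paragraph*{Denoiser family}
The denoiser is built from the filters
\[
\psi_0(x):=x,\qquad \psi_a(x):=\frac{x}{x^2+a}\quad(a>0).
\]
Since $\psi_a(R)=(RR\tran+aI)^{-1}R$, an iteration costs $O(N^3)$ arithmetic operations for fixed $K$.

\paragraph*{Estimation with finite statistics}
For an even probability measure $\nu$ and $0\le a,b\le K$, define
\begin{equation}\label{eq:stats}
\Gamma_{ab}(\nu):=\int\psi_a\psi_b\,d\nu,\qquad
\alpha_a(\nu):=(1-\beta)g_a(\nu)+\beta a\,g_a(\nu)^2,\qquad
g_a(\nu):=\int\frac{d\nu(x)}{x^2+a},
\end{equation}
except that $\alpha_0:=1$. Here $\beta$ is the aspect ratio, which is $M/N$ in the algorithm and its limit in the analysis. Up to $O(1/N)$, $\alpha_a(\nu_R)$ is the divergence per entry of $\psi_a$ at $R$. The parameter selection function is
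\begin{equation}\label{eq:T}
T(\Gamma,\alpha):=\mathop{\rm arg\,min}_{c:\ \alpha\tran c=1}c\tran(\Gamma+\lambda I)c
=\frac{(\Gamma+\lambda I)^{-1}\alpha}{\alpha\tran(\Gamma+\lambda I)^{-1}\alpha},
\qquad\lambda:=\frac{1+\Gamma_{00}}K .
\end{equation}
It is continuous. Comparison with $c=(1,0,\dots,0)$ shows that $\|T(\Gamma,\alpha)\|_2^2\le K+1$.

The constraint in \eqref{eq:T} makes $\Xtil_{k+1}$ divergence free, which is the Onsager correction of VAMP. If $R_k$ were $X^0$ plus Gaussian noise of energy $\tau$, Stein's identity would then give $|\Xtil_{k+1}-X^0|^2\approx|\Delta_k|^2-\tau$. Thus \eqref{eq:T} minimizes an unbiased risk estimate, in the spirit of \cite{CST13}, without knowing $\tau$. It is a finite-dimensional version of the rotationally invariant estimator of \cite{Troiani22}. The noise level is never used, and the rank enters only in line~\ref{line:out}.

\section{State Evolution in the Large System Limit}

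\subsection{Large System Limit}\label{sec:lsl}
We let $N\to\infty$ with $p\in(0,1]$ fixed and
\[
M/N\to\beta\in(0,1],\qquad r/M\to\rho\in(0,1),\qquad d:=1-(1-\rho)(1-\beta\rho).
\]
The matrix follows the random orthogonal model of \cite{CR09}:
\begin{equation}\label{eq:haar}
X^0=U\Sigma V\tran .
\end{equation}
Here $U$ and $V$ are Haar distributed orthogonal matrices, and $\Sigma$ is a deterministic $M\times N$ diagonal matrix with entries $L\ge s_1\ge\dots\ge s_M\ge0$, for a constant $L$. No lower bound is placed on the nonzero $s_i$. We do not yet require $\Sigma$ to have low rank.

The noise is $W_{ij}=w_{ij}/\sqrt N$, where the $w_{ij}$ are i.i.d.\ from a fixed law with mean zero, variance $\sigma^2\ge0$ and finite fourth moment. The matrices $U,V,B,W$ are independent. With this scaling, $|\Xhat-X^0|^2/\sigma^2$ is the ratio of the squared error per entry to the noise variance.

\subsection{Gaussian Equivalent Model}
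For this section, assume also that $\nu_{X^0}$ converges weakly to a law $\mu$. Let $G'$ be an independent matrix with i.i.d.\ $\mathcal N(0,1/N)$ entries, and set
\begin{equation}\label{eq:ref}
R^\circ:=X^0+\sqrt\tau\,G',\qquad\nu_\tau:=\lim_{N\to\infty}\nu_{R^\circ}.
\end{equation}
This weak limit exists in probability, as Theorem~\ref{thm:gen} below shows in passing. It is supported on $[-L-2\sqrt\tau,L+2\sqrt\tau]$.

\subsection{State Evolution Equations}
Starting from $v_0=\int x^2d\mu$, define
\begin{subequations}\label{eq:se}
\begin{align}
\tau_k&=\frac{(1-p)v_k+\sigma^2}{p},\label{eq:setau}\\
\bar\Gamma_k&=\Gamma(\nu_{\tau_k}),\qquad\bar\alpha_k=\alpha(\nu_{\tau_k}),\qquad\bar c_k=T(\bar\Gamma_k,\bar\alpha_k),\\
v_{k+1}&=\bar c_k\tran\bar\Gamma_k\bar c_k-\tau_k.\label{eq:sev}
\end{align}
\end{subequations}

\begin{theorem}\label{thm:se}
Under these assumptions, for all fixed $K$ and $k$, the following limits hold in probability:
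\begin{gather*}
\nu_{R_k}\to\nu_{\tau_k},\qquad(\Gamma_k,\alpha_k,c_k)\to(\bar\Gamma_k,\bar\alpha_k,\bar c_k),\\
|R_k-X^0|^2\to\tau_k,\qquad|\Xtil_k-X^0|^2\to v_k,\qquad
|\Xhat_k-X^0|^2\to d^2\tau_k+(1-d)^2v_{k+1}.
\end{gather*}
The last limit also holds in expectation.
\end{theorem}

The proof occupies Appendices~\ref{sec:net}--\ref{sec:sepf}. Although the same mask is reused in every iteration, the denoiser input has the singular value statistics of the Gaussian model \eqref{eq:ref}. This is an equivalence of the kind conjectured in \cite{He26}, for a linear entrywise stage.

\section{Minimax Optimal Completion with Auto-Tuning}

To solve \eqref{eq:se} for unknown $\mu$, we need a bound on \eqref{eq:sev} that holds for all spectra. Define the tail energy
\[
t_\rho(\nu):=\min\Big\{\int x^2d\nu_0:\ 0\le\nu_0\le\nu,\ \nu_0(\R)=1-\rho\Big\}.
\]
For $\nu=\nu_A$ and $\rho=r/M$, this equals $M^{-1}\sum_{i>r}s_i(A)^2$. On measures supported in a fixed interval, it is jointly continuous in $(\rho,\nu)$.

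\begin{theorem}\label{thm:tune}
\begin{enumerate}[(i)]
\item For all $L_1,\delta>0$ there is a $K$ with the following property. For every even probability measure $\nu$ on $[-L_1,L_1]$, the vector $c=T(\Gamma(\nu),\alpha(\nu))$ satisfies
\[
c\tran\Gamma(\nu)c\le\frac{t_\rho(\nu)}{(1-d)^2}+\delta .
\]
\item For all $\tau\ge0$, we have $t_\rho(\nu_\tau)\le t_\rho(\mu)+(1-d)\tau$.
\end{enumerate}
\end{theorem}

Appendix~\ref{sec:tunepf} contains the proof. If $X^0$ has rank at most $r$, the theorem gives $v_{k+1}\le\tau_kd/(1-d)+\delta$. Up to $\delta$, this is the value attained by an oracle that projects onto the true tangent space. Substituting it in \eqref{eq:setau} gives a recursion with slope
\begin{equation}\label{eq:q}
q:=\frac{(1-p)d}{p(1-d)},
\end{equation}
and $q<1$ exactly when $p>d$. This leads to our main result, which also covers matrices that are only approximately of low rank.

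\begin{theorem}\label{thm:upper}
Consider the model of Section~\ref{sec:lsl} with $p>d$, and put
\[
\Rcal^*:=\sigma^2\,\frac{d(1-d)}{p-d},\qquad C^*:=1+\frac{d(1-p)}{(1-d)(p-d)} .
\]
For every $\epsilon>0$ there are $K$ and $N_{\rm it}=O(\log(1/\epsilon))$, depending only on $(\epsilon,L,\sigma,p,\beta,\rho)$, such that the last output $\Xhat$ of Algorithm~\ref{algo} satisfies
\[
\limsup_{N\to\infty}\ \sup_{\|\Sigma\|\le L}\Big\{\Exp|\Xhat-X^0|^2-\frac{C^*}M\sum_{i>r}s_i^2\Big\}\le\Rcal^*+\epsilon .
\]
In particular, if $\sigma=0$ and $X^0$ has rank at most $r$, the limiting MSE is at most $\epsilon$.
\end{theorem}

For the converse, define the minimax risk
\[
\Rcal_N(L):=\inf_{\Xhat}\ \sup_{\|\Sigma\|\le L,\ \mathrm{rank}\,\Sigma\le r}\Exp|\Xhat-X^0|^2,
\]
where the infimum is over all measurable functions of $(Y,B)$.

\begin{theorem}\label{thm:lower}
Let the noise be Gaussian with $\sigma>0$. Then
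\[
\lim_{L\to\infty}\liminf_{N\to\infty}\Rcal_N(L)=\lim_{L\to\infty}\limsup_{N\to\infty}\Rcal_N(L)=
\begin{cases}\Rcal^*,&p>d,\\ \infty,&p\le d.\end{cases}
\]
\end{theorem}

Theorems~\ref{thm:upper} and~\ref{thm:lower} are proved in Appendices~\ref{sec:upperpf} and~\ref{sec:lowerpf}. When $d\ll p$, the risk is close to $\sigma^2d/p$, in agreement with \cite{CP10,CFMY19}. When $p=1$, it equals the lower bound $\sigma^2d$ for denoising given in \cite{DG14}.

\section{Conclusions}
At proportional rank, matrix completion in the random orthogonal model has no gap between the efficient and the unrestricted minimax risk. Adaptive VAMP attains that risk at every sampling rate above the degrees-of-freedom limit, without knowledge of the singular values. The results concern normalized MSE. We do not prove exact recovery of every entry in the noiseless case, and our bound on the number of filters $K$ comes from compactness and is not explicit. Ranks $r=o(N)$ and deterministic incoherent singular vectors are also outside the present analysis.

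\appendices

\section{Convergence of Matrix Sequences}\label{sec:net}

We write $A\approx A'$ if $|A-A'|\to0$ in probability. ``With high probability'' (w.h.p.) means with probability tending to one. The proof expands the iterates in graph matrices \cite{AMP16}. Related expansions are used for vector iterations in \cite{JP25} and for the Lov\'asz theta function in \cite{PX26}. All the facts we need about them are proved here.

\paragraph*{Independent labels}
Let $G$ be a matrix with i.i.d.\ $\mathcal N(0,1/N)$ entries, independent of $(G',W,B)$. Let $u_i,v_i$ be its singular vectors, in decreasing order of singular value. The law of $G$ is invariant under rotations on both sides. Hence $\sum_is_iu_iv_i\tran$ has the law \eqref{eq:haar}, and we take it to be $X^0$. Everything is now a function of the i.i.d.\ labels
\[
\omega_{ij}:=(\sqrt NG_{ij},\ \sqrt NG'_{ij},\ w_{ij},\ B_{ij}).
\]

The singular value distribution of $G$ converges to an atomless law on $[0,2]$, and $\|G\|\le2+o(1)$ w.h.p.\ \cite{BS10}. Let $f$ be the bounded monotone map that carries this law to the limiting law of the $s_i$. For an odd polynomial $h$, the quantity $|X^0-h(G)|$ converges to the $L^2$ distance between $f$ and $h$ under the first law. Odd polynomials are dense in this space. Therefore, for every $\epsilon>0$, there is an odd polynomial $h$ with
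\begin{equation}\label{eq:h}
|X^0-h(G)|\le\epsilon\quad\text{w.h.p.}
\end{equation}

\paragraph*{Networks}
We use square matrices indexed by the disjoint union of the $M$ rows and the $N$ columns. An $M\times N$ matrix is identified with the upper right block. The projections onto the two index sets are $\Pi_{\rm r}$ and $\Pi_{\rm c}$.

A \emph{color} is a function $\chi$ of one label with $\Exp\chi=0$ and $\Exp\chi^4<\infty$. A \emph{network} $\gamma$ is a finite connected simple graph with two distinct marked vertices, its \emph{start} and its \emph{end}. Each vertex has type row or column. Each edge $e$ joins vertices of different types and carries a color $\chi_e$. If $\gamma$ has $n(\gamma)$ vertices, its matrix is
\[
H_\gamma(i,j):=N^{-(n(\gamma)-1)/2}\sum_f\prod_e\chi_e(\omega_{f(e)}).
\]
The sum is over injective type-preserving maps $f$ from vertices to indices that send the start to $i$ and the end to $j$. The diagonal of $H_\gamma$ is zero. Exchanging start and end gives a network $\gamma\tran$ with $H_{\gamma\tran}=H_\gamma\tran$. For example, $G$ is the matrix of a single edge.

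A \emph{block} is a network whose start and end are adjacent and which stays connected when any one vertex is deleted. A \emph{word} $\gamma_1\cdots\gamma_l$ is obtained from blocks by gluing the end of each to the start of the next, with matching types. A \emph{chain} is a word with $l\ge2$. The start and end of a chain are not adjacent. If they have different types, joining them by an edge produces a block.

For words $\gamma,\gamma'$, let $m(\gamma)$ be the number of row vertices of $\gamma$ and put
\begin{equation}\label{eq:ip}
\lbkt{\gamma,\gamma'}:=\beta^{m(\gamma)-1}\sum_\pi\prod_e\Exp[\chi_e\chi'_{\pi(e)}].
\end{equation}
The sum is over graph isomorphisms $\pi:\gamma\to\gamma'$ that preserve types, start and end. Such a map sends the glued vertices, which are the cut vertices, to each other in order. Hence words of different lengths are orthogonal, and
\begin{equation}\label{eq:factor}
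\lbkt{\gamma_1\cdots\gamma_l,\gamma'_1\cdots\gamma'_l}=\beta^{j}\prod_{i=1}^l\lbkt{\gamma_i,\gamma'_i},
\end{equation}
where $j$ is the number of glued vertices of column type.

\begin{lemma}\label{lem:count}
\begin{enumerate}[(a)]
\item For words $\gamma,\gamma'$, we have $\bkt{H_\gamma,H_{\gamma'}}\to\lbkt{\gamma,\gamma'}$ in probability.
\item Let $\gamma_0$ be a block whose end has the type of the start of $\gamma=\gamma_1\cdots\gamma_l$. Then
\[
H_{\gamma_0}H_\gamma\approx H_{\gamma_0\gamma}+\kappa\,\lbkt{\gamma_0,\gamma_1\tran}\,H_{\gamma_2\cdots\gamma_l}.
\]
Here $\kappa=1$ if $\gamma_0$ starts at a row and $\kappa=\beta$ otherwise. For $l=1$, the last matrix means the projection onto the type at which $\gamma_0$ starts.
\end{enumerate}
\end{lemma}

\begin{proof}
Both parts concern a product of sums over two networks, say with $n$ and $n'$ vertices. Sort the pairs of maps according to which vertices of the first network receive the same index as which vertices of the second. There are finitely many patterns. A pattern merges the networks along a set $Q$ of shared vertices, and the sum runs over injective maps of the merged graph. This graph has $n+n'-\#Q$ vertices.

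On each edge common to both networks, write $\chi\chi'=\Exp[\chi\chi']+(\chi\chi'-\Exp[\chi\chi'])$ and multiply out. In each resulting term, call an edge \emph{erased} if the constant was chosen. Every other edge carries a centered square-integrable function. Let $Q_0$ be the set of vertices all of whose edges are erased. In part (b), exclude from $Q_0$ the start of $\gamma_0$ and the end of $\gamma$, whose indices are not summed. Since erased edges are common edges,
\begin{equation}\label{eq:closed}
Q_0\subseteq Q,\quad\text{and every neighbor of a vertex of $Q_0$ lies in $Q$.}
\end{equation}

Summing over the indices of $Q_0$ gives a deterministic factor $O(N^{\#Q_0})$. In the second moment of the remaining sum, two maps contribute only if they send the unerased edges to the same set of entries. The first map then determines the second up to $O(1)$ choices. Before normalization, the second moment of the term, summed over all entries in part (b), is therefore
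\begin{equation}\label{eq:power}
O\big(N^{2\#Q_0}\cdot N^{n+n'-\#Q-\#Q_0}\big).
\end{equation}

For (a), the squared normalization is $M^{-2}N^{-(n+n'-2)}$, so \eqref{eq:power} becomes $O(N^{\#Q_0-\#Q})$. A term is negligible unless $Q_0=Q$. In that case \eqref{eq:closed} and connectivity show that $Q$ contains all vertices of both networks, and all edges are erased. These terms are deterministic and correspond to the isomorphisms $\pi$. Their sum converges to \eqref{eq:ip}.

For (b), the squared normalization is $M^{-1}N^{-(n+n'-2)}$, which gives $O(N^{1+\#Q_0-\#Q})$. The pattern with $\#Q=1$ is exactly $H_{\gamma_0\gamma}$. Any other term is negligible unless $\#Q_0\ge\#Q-1\ge1$, which we now assume.

The set $Q_0$ omits the start of the connected graph $\gamma_0$, so \eqref{eq:closed} rules out $Q_0=Q$. Thus $Q=Q_0\cup\{z\}$ for a single vertex $z$. The graph $\gamma_0-z$ is connected, so \eqref{eq:closed} shows that $Q_0$ is all of $\gamma_0-z$. Hence $z$ is the start of $\gamma_0$. Every edge of $\gamma_0$ is erased, so $\gamma_0$ is a subgraph of $\gamma$, and the start of $\gamma$ lies in $Q_0$.

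This subgraph contains the start of $\gamma$ and has no cut vertex, so it lies in $\gamma_1$. Since $\gamma_1-z$ is connected and meets $Q_0$, it equals $Q_0$. All edges of $\gamma_1$ are then erased, so the subgraph is $\gamma_1$. The end of $\gamma_1$ is not in $Q_0$, because it is either the end of $\gamma$ or has an unerased edge in $\gamma_2$. It must therefore be $z$.

The surviving terms thus correspond to isomorphisms $\gamma_0\to\gamma_1\tran$. In each, the sum over the indices of $Q_0$ gives $N^{n(\gamma_0)-1}(\kappa\beta^{m(\gamma_0)-1}+o(1))$. The power of $N$ cancels against the normalization, and what remains is $H_{\gamma_2\cdots\gamma_l}$.
\end{proof}

\section{A General Convergence Result}\label{sec:gen}

A \emph{combination} is a finite linear combination of words, or the corresponding matrix, with words and coefficients independent of $N$. We extend $\lbkt{\cdot,\cdot}$ bilinearly. A combination $Z$ of row-to-column blocks is \emph{admissible} if $\lbkt{G,Z}=0$. Define two classes of sequences of random $M\times N$ matrices:
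\begin{itemize}
\item $E\in\Ecal$ if, for every $\epsilon>0$, some admissible $Z$ satisfies $|E-Z|\le\epsilon$ w.h.p.
\item $F\in\Fcal$ if, for every $\epsilon>0$, some combination $F'$ of $G$ and row-to-column chains satisfies $|F-F'|\le\epsilon$ w.h.p.
\end{itemize}
Both are linear spaces and are closed under $\approx$. By Lemma~\ref{lem:count}(a), the norms of their members converge in probability to constants, and
\begin{equation}\label{eq:orth}
\bkt{E,F}\to0\qquad(E\in\Ecal,\ F\in\Fcal).
\end{equation}
The next theorem shows that the two stages of VAMP map these classes to each other.

\begin{theorem}\label{thm:gen}
Let $S:=B/p-1$, taken entrywise. All limits below are in probability.
\begin{enumerate}[(a)]
\item If $F\in\Fcal$ and $|F|^2\to v$, then $E:=S\circ F+B\circ W/p$ lies in $\Ecal$, and $|E|^2\to((1-p)v+\sigma^2)/p$.
\item $X^0\in\Fcal$.
\item Let $E\in\Ecal$ with $|E|^2\to\tau$, and let $R=X^0+E$. Then $\nu_R$ and $\nu_{R^\circ}$ have a common weak limit $\nu_\tau$, and $|R|^2\to\int x^2d\nu_\tau$. Moreover, for all $a\ge0$,
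\[
\psi_a(R)-\alpha_a(\nu_\tau)E\in\Fcal .
\]
\end{enumerate}
\end{theorem}

\begin{proof}
(a) The entries of $S$ are bounded, so it suffices to treat $F=bG+\sum_\gamma b_\gamma H_\gamma$ with chains $\gamma$. The matrix $S\circ H_\gamma$ is the matrix of the block obtained by joining the start and end of $\gamma$ with an edge of color $S$. By \eqref{eq:ip}, adding this edge multiplies inner products by $\Exp S_{ij}^2=(1-p)/p$. The rest of $E$ is a single edge of color $bS_{ij}\sqrt NG_{ij}+B_{ij}w_{ij}/p$. This color is centered and uncorrelated with $G_{ij}$, and its variance is $b^2(1-p)/p+\sigma^2/p$. The claim follows.

For (b) and (c) we proceed in three steps. For an $M\times N$ matrix $A$, let $\mathsf A$ be its symmetric dilation, with off-diagonal blocks $A$ and $A\tran$.

\emph{Step 1: Formal products.}
Let $A_1,\dots,A_l$ be combinations of row-to-column blocks. Expand each $\mathsf A_i$ into these blocks and their reversals. Define $[A_1,\dots,A_l]$ by replacing each product of blocks in $\mathsf A_1\cdots\mathsf A_l$ by the matrix of the corresponding word, or by zero if the types do not match. The empty bracket is the identity. Lemma~\ref{lem:count}(b) gives
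\begin{equation}\label{eq:wick}
\mathsf A_0[A_1,\dots,A_l]\approx[A_0,\dots,A_l]+\lbkt{A_0,A_1}(\Pi_{\rm r}+\beta\Pi_{\rm c})[A_2,\dots,A_l].
\end{equation}
Also $\mathsf A_0\Pi_{\rm r}=\Pi_{\rm c}\mathsf A_0$ and $\mathsf A_0\Pi_{\rm c}=\Pi_{\rm r}\mathsf A_0$.

Fix $\tau$. An \emph{expression} $P$ is a formal complex linear combination of symbols $\Pi[A_1,\dots,A_l]$, where $\Pi\in\{\Pi_{\rm r},\Pi_{\rm c}\}$ and each $A_i$ is one of two letters. For an admissible $Z$ with $\lbkt{Z,Z}=\tau$, let $P(Z)$ be the matrix obtained by substituting $G$ and $Z$ for the letters. By \eqref{eq:wick}, there are linear maps $\hat g,\hat z$ on expressions, depending only on $(\beta,\tau)$, such that
\begin{equation}\label{eq:ops}
\mathsf GP(Z)\approx(\hat gP)(Z),\qquad\mathsf ZP(Z)\approx(\hat zP)(Z).
\end{equation}
By Lemma~\ref{lem:count}(a) and \eqref{eq:factor}, $|P(Z)|$ has a limit that depends only on $(P,\beta,\tau)$.

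Since $\|G\|$ is bounded w.h.p., the first relation in \eqref{eq:ops} can be iterated. Thus $h(\mathsf G)P(Z)\approx(h(\hat g)P)(Z)$ for every polynomial $h$. Take $P=\mathbf 1$, the expression for the identity, and let $h$ be odd. The upper right block shows that $h(G)$ is asymptotically a combination of $G$ and chains. Together with \eqref{eq:h}, this proves (b).

\emph{Step 2: Resolvents.}
Fix an odd polynomial $h$ and a number $a>0$. Let $\zeta=\mathrm i\sqrt a$ and $\mathsf R_Z=h(\mathsf G)+\mathsf Z$. For a complex polynomial $\pi$, put $P_\pi:=\pi(h(\hat g)+\hat z)\mathbf 1$. Step 1 gives
\begin{equation}\label{eq:res}
(\mathsf R_Z-\zeta)P_\pi(Z)-I\approx P_{(x-\zeta)\pi-1}(Z).
\end{equation}

The matrix $Z^\circ:=\sqrt\tau G'$ is admissible, and $\|Z^\circ\|$ and $\|\mathsf R_{Z^\circ}\|$ are at most a constant $L_2$ w.h.p. For this choice both relations in \eqref{eq:ops} can be iterated, so $P_\pi(Z^\circ)\approx\pi(\mathsf R_{Z^\circ})$. The limit of $|P_\pi(Z)|$ does not depend on $Z$. Hence, for every $Z$ and $\pi$,
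\[
\lim|P_\pi(Z)|\le(1+1/\beta)^{1/2}\max_{|x|\le L_2}|\pi(x)| .
\]

Now choose $\pi$ so that $(x-\zeta)\pi(x)-1$ is uniformly small on $[-L_2,L_2]$. Multiply \eqref{eq:res} by the resolvent, whose operator norm is at most $a^{-1/2}$. We conclude that, for every $\epsilon>0$, there is an expression $P$, \emph{the same for all} $Z$, with
\begin{equation}\label{eq:approx}
|(\mathsf R_Z-\zeta)^{-1}-P(Z)|\le\epsilon\quad\text{w.h.p.}
\end{equation}

\emph{Step 3: Comparison with Gaussian noise.}
Given $\epsilon$, choose $h$ as in \eqref{eq:h}. Choose an admissible $Z$ with $|E-Z|\le\epsilon$ w.h.p. By rescaling a closer approximation, we may assume $\lbkt{Z,Z}=\tau$. Take $P$ from \eqref{eq:approx}. The resolvent is Lipschitz in Frobenius norm with constant $1/a$. So w.h.p.
\begin{equation}\label{eq:both}
|(\mathsf R-\zeta)^{-1}-P(Z)|\le C\epsilon,\qquad|(\mathsf R^\circ-\zeta)^{-1}-P(Z^\circ)|\le C\epsilon,
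\end{equation}
where $C$ denotes constants depending only on $a$.

The upper left block of $(\mathsf R-\zeta)^{-1}$ is $\zeta(RR\tran+aI)^{-1}$. Network matrices have zero diagonal, so the normalized trace of the same block of $P(Z)$ is the coefficient of $\Pi_{\rm r}[\,]$ in $P$. Hence $g_a(\nu_R)$ and $g_a(\nu_{R^\circ})$ are w.h.p.\ within $C\epsilon$ of the same constant. As $\epsilon$ is arbitrary, they have a common limit for every $a>0$. By (b) and \eqref{eq:orth}, both $|R|^2$ and $|R^\circ|^2$ converge to $\int x^2d\mu+\tau$. This gives tightness, and convergence of the Stieltjes transforms $g_a$ gives the common weak limit $\nu_\tau$. Since $\|R^\circ\|$ is bounded w.h.p., the limit of $|R^\circ|^2$ equals $\int x^2d\nu_\tau$.

The upper right block of $(\mathsf R-\zeta)^{-1}$ is $\psi_a(R)$. The real part of the same block of $P(Z)$ has the form $bZ+F'$. Here $b$ depends only on $P$, and $F'$ is a combination of $G$ and chains. Thus
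\begin{equation}\label{eq:b}
|\psi_a(R)-bZ-F'|\le C\epsilon\quad\text{w.h.p.}
\end{equation}

To identify $b$, apply the same reasoning to $R^\circ$. It shows that $\bkt{\psi_a(R^\circ),Z^\circ}$ is w.h.p.\ within $C\epsilon\sqrt\tau+o(1)$ of $b\tau$. This variable is bounded in $L^2$, so the same holds for its mean. With $D=(RR\tran+aI)^{-1}$, differentiation of $\psi_a(R)=DR$ gives
\[
\sum_{i,j}\frac{\partial\psi_a(R)_{ij}}{\partial R_{ij}}=(N-M+a\Tr D)\Tr D-\|DR\|_F^2 .
\]
Since $\|DR\|_F^2\le M/(4a)$, Gaussian integration by parts yields $\Exp\bkt{\psi_a(R^\circ),Z^\circ}\to\tau\alpha_a(\nu_\tau)$. Therefore $|b-\alpha_a(\nu_\tau)|\sqrt\tau\le C\epsilon$. Substituting in \eqref{eq:b}, we find that $\psi_a(R)-\alpha_a(\nu_\tau)E$ is w.h.p.\ within $C\epsilon$ of $F'$. This proves (c) for $a>0$. For $a=0$, the claim is (b).
\end{proof}

\section{Proof of Theorem~\ref{thm:se}}\label{sec:sepf}

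Put $E_k:=R_k-X^0$ and $F_k:=X^0-\Xtil_k$. Lines~\ref{line:lin}, \ref{line:den} and~\ref{line:out} of the algorithm read
\[
E_k=S\circ F_k+B\circ W/p,\qquad\Delta_k=E_k+F_{k+1},\qquad\Xhat_k-X^0=d_NE_k-(1-d_N)F_{k+1}.
\]
We show by induction that $F_k\in\Fcal$ and $|F_k|^2\to v_k$. For $k=0$, this is Theorem~\ref{thm:gen}(b).

Assume it holds for $k$. By Theorem~\ref{thm:gen}(a), $E_k\in\Ecal$ and $|E_k|^2\to\tau_k$. By part (c), $\nu_{R_k}\to\nu_{\tau_k}$ with convergence of second moments. All integrands in \eqref{eq:stats} other than $\psi_0^2$ are bounded and continuous. Hence $(\Gamma_k,\alpha_k)\to(\bar\Gamma_k,\bar\alpha_k)$, and continuity of $T$ gives $c_k\to\bar c_k$. As in \cite{FSSR17}, the fitted parameters can now be replaced by their limits. Since $\bar\alpha_k\tran\bar c_k=1$,
\[
F_{k+1}=\Delta_k-E_k\approx\sum_{a=0}^K\bar c_{ka}\big(\psi_a(R_k)-\bar\alpha_{ka}E_k\big)\in\Fcal .
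\]
We have $|\Delta_k|^2=c_k\tran\Gamma_kc_k$, and $\bkt{E_k,F_{k+1}}\to0$ by \eqref{eq:orth}. Therefore $|F_{k+1}|^2\to\bar c_k\tran\bar\Gamma_k\bar c_k-\tau_k=v_{k+1}$, which closes the induction. The same orthogonality gives the limit of $|\Xhat_k-X^0|^2$.

Finally, $\|c_k\|_2^2\le K+1$ and $|\psi_a(x)|\le|x|$ for $a=0,\dots,K$. It follows that $|\Xhat_k|\le C(L+|W|)$ for a deterministic $C=C(k,K,p)$. Since $|W|^2$ is bounded in $L^2$, the last limit holds in expectation. \hfill$\square$

\section{Auto-Tuning Details and Proof of Theorem~\ref{thm:tune}}\label{sec:tunepf}

\subsection{Monotonicity of Fisher Information}
For a finite, compactly supported measure $\nu$ and $\phi\in C^1$, define
\[
A_0(\phi,\nu):=\iint\frac{\phi(x)-\phi(y)}{x-y}\,d\nu(x)\,d\nu(y),\qquad
\Phi(\nu):=\sup_\phi\Big\{2A_0(\phi,\nu)-\int\phi^2d\nu\Big\}.
\]
This is Voiculescu's free Fisher information. We use the following known formula \cite{Voic98}, \cite[Ch.~8]{MS17}: $\Phi(\nu)$ is finite if and only if $\nu$ has a density $f\in L^3(\R)$, and in that case
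\begin{equation}\label{eq:voic}
\Phi(\nu)=\frac{4\pi^2}3\int f^3\,dx .
\end{equation}
The formula is usually stated for probability measures. It extends to finite measures because both sides are homogeneous of degree three in $\nu$.

For even $\nu$ and odd $\phi\in C^1$, we need the rectangular version (cf.\ \cite{BG09}):
\[
A(\phi,\nu):=\beta A_0(\phi,\nu)+(1-\beta)\int\frac{\phi(x)}x\,d\nu,\qquad
\Ical(\nu):=\sup_{\phi\ \rm odd}\Big\{2A(\phi,\nu)-\int\phi^2d\nu\Big\}.
\]
Evenness of $\nu$ gives $A_0(\psi_a,\nu)=a\,g_a(\nu)^2$ for $a>0$. Hence $A(\psi_a,\nu)=\alpha_a(\nu)$ for probability measures, including the case $a=0$. Rescaling $\phi$ shows that
\begin{equation}\label{eq:dual}
\frac1{\Ical(\nu)}=\inf\Big\{\int\phi^2d\nu:\ \phi\text{ odd},\ A(\phi,\nu)=1\Big\}.
\end{equation}

\begin{lemma}\label{lem:fisher}
For every finite, even, compactly supported $\nu$,
\begin{equation}\label{eq:local}
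\Ical(\nu)=\beta^2\Phi(\nu)+(1-\beta)^2\int x^{-2}d\nu,
\end{equation}
where the last term is omitted if $\beta=1$. If $\nu$ is also a probability measure, then $1/\Ical(\nu)\le t_\rho(\nu)/(1-d)^2$.
\end{lemma}

\begin{proof}
For even $\nu$, the functional $A_0$ vanishes on even functions, so the supremum defining $\Phi$ can be restricted to odd $\phi$. This proves \eqref{eq:local} when $\beta=1$.

Let $\beta<1$. We have $A(\psi_a,\nu)\ge(1-\beta)g_a$ and $\int\psi_a^2d\nu\le g_a$. The test function $(1-\beta)\psi_a$ therefore gives $\Ical(\nu)\ge(1-\beta)^2g_a$. Letting $a\downarrow0$, we see that both sides of \eqref{eq:local} are infinite unless $1/x\in L^2(\nu)$.

Suppose $1/x\in L^2(\nu)$. Then $A(\cdot,\nu)$ is bounded on $L^2(\nu)$ exactly when $A_0(\cdot,\nu)$ is, so we may assume that both are. Write $A_0(\phi,\nu)=\int\xi\phi\,d\nu$ with $\xi$ odd. Then $\Phi(\nu)=\int\xi^2d\nu$ and $\Ical(\nu)=\int(\beta\xi+(1-\beta)/x)^2d\nu$. The cross term vanishes, since $g_a$ stays bounded and
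\[
\int\frac{\xi}x\,d\nu=\lim_{a\downarrow0}\int\xi\psi_a\,d\nu=\lim_{a\downarrow0}a\,g_a^2=0 .
\]
This proves \eqref{eq:local}.

By \eqref{eq:voic} and \eqref{eq:local}, $\Ical$ is monotone: if $\nu_0\le\nu$, then $\Ical(\nu_0)\le\Ical(\nu)$. Let $\nu_0$ be an even minimizer in the definition of $t_\rho(\nu)$. It has mass $1-\rho$, so
\[
A(\psi_0,\nu_0)=\beta(1-\rho)^2+(1-\beta)(1-\rho)=1-d .
\]
Using $\phi=\psi_0/(1-d)$ in \eqref{eq:dual} for $\nu_0$, we obtain $1/\Ical(\nu)\le1/\Ical(\nu_0)\le t_\rho(\nu)/(1-d)^2$.
\end{proof}

\subsection{Proof of Part (i)}
We first show that $\psi_1,\psi_2,\dots$ span a dense subspace of the odd functions in $C^1[-L_1,L_1]$. Suppose that a continuous linear functional $\Lambda$ vanishes on all of them. The function
\[
\Lambda(\psi_z)=\sum_{j\ge0}(-1)^jz^{-j-1}\Lambda(x^{2j+1})
\]
is analytic in a neighborhood of $z=\infty$ and vanishes at all large integers. So $\Lambda$ vanishes on odd polynomials, and hence $\Lambda=0$. Density follows from the Hahn--Banach theorem.

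Let $V_K(\nu)$ be the minimum value in \eqref{eq:T} for $(\Gamma(\nu),\alpha(\nu))$. It is weakly continuous in $\nu$ on the compact set of even probability measures on $[-L_1,L_1]$. It is nonincreasing in $K$, since the feasible set grows and $\lambda$ decreases. Both $A(\phi,\nu)$ and $\int\phi^2d\nu$ are continuous in the $C^1$ norm of $\phi$. By density, \eqref{eq:dual} and Lemma~\ref{lem:fisher},
\[
\lim_{K\to\infty}V_K(\nu)\le\frac1{\Ical(\nu)}\le\frac{t_\rho(\nu)}{(1-d)^2}.
\]
The continuous functions $(V_K-t_\rho/(1-d)^2)_+$ thus decrease to zero, and by Dini's theorem they do so uniformly. Since $c\tran\Gamma(\nu)c\le V_K(\nu)$, part (i) follows.

\subsection{Proof of Part (ii)}
Condition on $X^0$. Let the columns of $V_1$ be its first $r$ right singular vectors, and let $V_2$ complete them to an orthonormal basis. Let $P$ be an orthogonal projection of rank $r$, chosen as a function of $R^\circ V_1$, whose range contains the columns of $R^\circ V_1$. Since $PR^\circ$ has rank at most $r$, the Eckart--Young theorem gives
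\[
\sum_{i>r}s_i(R^\circ)^2\le\|(I-P)R^\circ\|_F^2=\|(I-P)(X^0V_2+\sqrt\tau\,G'V_2)\|_F^2 .
\]
The Gaussian matrix $G'V_2$ is independent of $R^\circ V_1$, and hence of $P$. The expectation of the right side is therefore at most
\[
\sum_{i>r}s_i^2+\tau\frac{(M-r)(N-r)}N .
\]
After division by $M$, this bound converges to $t_\rho(\mu)+(1-d)\tau$, while the left side converges in probability to $t_\rho(\nu_\tau)$. Fatou's lemma completes the proof. \hfill$\square$

\section{Proof of Theorem~\ref{thm:upper}}\label{sec:upperpf}

With $q$ as in \eqref{eq:q}, we have $p(1-q)=(p-d)/(1-d)$. Set
\[
\tau_{\max}:=\frac{L^2+\sigma^2}p+\frac{1-d}{p-d}\Big(\sigma^2+\frac{L^2}{(1-d)^2}+1\Big),\qquad L_1:=L+2\sqrt{\tau_{\max}} .
\]
Fix $\delta\in(0,1]$ and take $K$ from Theorem~\ref{thm:tune}(i).

First suppose that $\nu_{X^0}\to\mu$, and put $t:=t_\rho(\mu)\le L^2$. Whenever $\tau_k\le\tau_{\max}$, Theorem~\ref{thm:tune} and \eqref{eq:sev} give
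\begin{equation}\label{eq:vbound}
v_{k+1}\le\frac d{1-d}\,\tau_k+\frac t{(1-d)^2}+\delta .
\end{equation}
Since $\tau_0\le(L^2+\sigma^2)/p$, induction using \eqref{eq:setau} shows that, for all $k$,
\[
\tau_k\le q^k\tau_0+\frac{1-d}{p-d}\Big[\sigma^2+(1-p)\Big(\frac t{(1-d)^2}+\delta\Big)\Big]\le\tau_{\max}.
\]
By Theorem~\ref{thm:se} and \eqref{eq:vbound},
\[
\lim_{N\to\infty}\Exp|\Xhat_k-X^0|^2\le d\tau_k+t+\delta\le\Rcal^*+C^*(t+\delta)+q^k\tau_{\max}.
\]
Choose $\delta\le\epsilon/(2C^*)$, and choose $k=N_{\rm it}-1$ with $q^k\tau_{\max}\le\epsilon/2$. These choices do not depend on $\mu$.

If the uniform statement failed, it would fail along some sequence of matrices $\Sigma$. Along a subsequence, $\nu_{X^0}$ converges to some $\mu$, and then $M^{-1}\sum_{i>r}s_i^2\to t_\rho(\mu)$. This contradicts the last display. \hfill$\square$

\section{Proof of Theorem~\ref{thm:lower}}\label{sec:lowerpf}

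The upper bound is Theorem~\ref{thm:upper}. For the lower bound, we use the van Trees argument \cite{GL95} near a matrix with large singular values, followed by a leverage score calculation like that of \cite{Mourtada22}. Since $\Rcal_N(L)$ is nondecreasing in $L$, the limit $\Rcal_\infty:=\lim_L\liminf_N\Rcal_N(L)$ exists in $[0,\infty]$.

\paragraph*{A local prior}
Fix $\ell>0$ and let $s=\ell\sigma$. Let $\theta=(\Theta_1,\Theta_2)$, where $\Theta_1\in\R^{M\times r}$ and $\Theta_2\in\R^{r\times(N-r)}$ have i.i.d.\ $\mathcal N(0,s/N)$ entries. The dimension of $\theta$ is $d_NMN$. Put
\[
\Psi(\theta):=\left(\ell\begin{bmatrix}I_r\\0\end{bmatrix}+\Theta_1\right)\begin{bmatrix}I_r&\Theta_2/\ell\end{bmatrix},
\qquad X^0:=U\Psi(\theta)V\tran .
\]
Given $\theta$, the matrix $X^0$ follows \eqref{eq:haar} and has rank at most $r$. With probability tending to one, its norm is at most $L:=(\ell+3\sqrt s)(1+3\sqrt s/\ell)$.

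In the definition of $\Rcal_N(L)$ we may assume $\|\Xhat\|\le L$, by projecting onto this convex set. Since $\Exp|X^0|^4$ is bounded, the event $\|X^0\|>L$ contributes $o(1)$ to the risk. So $\Rcal_N(L)+o(1)$ is at least the Bayes risk of bounded estimators under this prior. We also reveal $U$ and $V$ to the estimator, which can only lower that risk.

\paragraph*{The information inequality}
Condition on $(U,V,B)$, and let $P_B$ be the projection onto the observed entries. The Jacobian of $\theta\mapsto X^0$ is $J_0+J_1(\theta)$. Here $J_0$ is a constant isometry, and
\[
J_1(\theta)\theta'=\ell^{-1}U\begin{bmatrix}0&\Theta'_1\Theta_2+\Theta_1\Theta'_2\end{bmatrix}V\tran .
\]
Thus $\Exp J_1=0$ and $\Exp J_1\tran J_1\preceq(s/\ell^2)I$. Let $\xi$ be the gradient in $\theta$ of the joint log density of $\theta$ and the observations. Integration by parts gives $\Exp[\mathrm{vec}(\Xhat-X^0)\xi\tran]=J_0$. Moreover,
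\[
\Exp\,\xi\xi\tran=\frac N{\sigma^2}\Exp\big[(J_0+J_1)\tran P_B(J_0+J_1)\big]+\frac NsI
\preceq\frac N{\sigma^2}\big(J_0\tran P_BJ_0+\eta I\big),\qquad\eta:=\frac{2\sigma}\ell .
\]
The Cauchy--Schwarz inequality gives $\Exp\|\Xhat-X^0\|_F^2\ge\Tr\big(J_0(\Exp\,\xi\xi\tran)^{-1}J_0\tran\big)$. Averaging over $(U,V,B)$, we obtain
\begin{equation}\label{eq:vt}
\Rcal_N(L)+o(1)\ge\sigma^2y_N,\qquad y_N:=\frac1{MN}\Exp\Tr(\Omega+\eta I)^{-1},\qquad\Omega:=J_0\tran P_BJ_0 .
\end{equation}

\paragraph*{Leverage scores}
Let $a_e\tran$ be the row of $J_0$ for the entry $e$. Then $\sum_ea_ea_e\tran=I$ and $\Omega=\sum_eB_ea_ea_e\tran$. The variable
\[
z_e:=a_e\tran(\Omega-B_ea_ea_e\tran+\eta I)^{-1}a_e
\]
is independent of $B_e$. The Sherman--Morrison formula gives $a_e\tran(\Omega+\eta I)^{-1}a_e=z_e/(1+B_ez_e)$. Let $z$ be $z_e$ at a uniformly random entry, and put $u_N:=p\,\Exp[z/(1+z)]<p$. Summing over $e$, with and without the weights $B_e$, gives
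\[
u_N=\frac1{MN}\Exp\Tr\big[\Omega(\Omega+\eta I)^{-1}\big]=d_N-\eta y_N,\qquad y_N=u_N+(1-p)\Exp z .
\]
By Jensen's inequality, $\Exp z\ge u_N/(p-u_N)$. Hence
\begin{equation}\label{eq:jensen}
y_N(p-u_N)\ge u_N(1-u_N).
\end{equation}

Suppose that $\Rcal_\infty$ is finite. Let $y:=\liminf_Ny_N$ and $u:=d-\eta y$. By \eqref{eq:vt}, $y\le\Rcal_\infty/\sigma^2$ for every $\eta$. Passing to the limit in \eqref{eq:jensen} along a subsequence gives $u\le p$ and $\Rcal_\infty(p-u)\ge\sigma^2u(1-u)$. Now let $\ell\to\infty$. Then $\eta\to0$ and $u\to d$, so
\[
\Rcal_\infty(p-d)\ge\sigma^2d(1-d)>0 .
\]
This forces $p>d$ and $\Rcal_\infty\ge\Rcal^*$. \hfill$\square$

\end{document}
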